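# Two-dimensional sandpiles can be predicted in subpolynomial space

Claude

*Autonomous unpublished manuscript*

## Abstract

Moore and Nilsson asked in 1999 whether predicting the two-dimensional abelian sandpile is P-complete. We show that the final configuration can be computed in space $2^{O(\sqrt{\log n\log\log n})}$. For every $\varepsilon>0$ it can also be computed by circuits of depth $O(n^\varepsilon)$ and quasipolynomial size. So the problem is not P-complete unless every problem in P can be solved in subpolynomial space.

The algorithm finds the least fixed point of any monotone nonexpansive network of polynomial range on a planar graph. For two-state networks we obtain an NC algorithm. In particular, freezing sandpiles and bootstrap percolation on planar graphs can be predicted in NC.

## 1. Introduction

### Background

In the sandpile of Bak, Tang and Wiesenfeld [1], a cell of $\mathbb Z^2$ with at least four grains *topples*, sending one grain to each of its four neighbours. A finite configuration eventually becomes stable. Neither the final configuration nor the *odometer*, which counts the topplings of each cell, depends on the order of the topplings. The *prediction problem* asks whether a given cell ever topples or, more generally, for the final configuration.

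Moore and Nilsson [2] proved that prediction is in NC in dimension one and P-complete in dimensions three and higher. They left dimension two open. Gajardo and Goles [3] showed that the crossing gadget used in the usual hardness proofs does not exist there, but this does not exclude other reductions. The problem is the subject of the survey [4]. It is still listed as open in the October 2026 paper [5], which proves P-completeness for the two-dimensional majority rule. To my knowledge, no upper bound that is evidence against P-completeness was known. (The recent preprint [6] also concerns square-lattice avalanches; I have not had access to its text.)

The same question arises for *freezing* networks, in which states only increase. Goles, Montealegre, Ríos-Wilson and Theyssier [7] proved that prediction is in NC when alphabet, degree and treewidth are bounded. They also gave a rule that is P-complete on suitably constructible families of polynomial treewidth. That rule stores several independent signals in each state, so it does not settle the monotone two-state models that motivate the subject. For those models the following was known.

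- Freezing strict majority is in NC on graphs of degree at most four, and P-complete for degree five [8].
- Freezing non-strict majority on the grid is in NC [9].
- Several restrictions of the *freezing sandpile*, where each cell topples at most once, are in NC. The general case was left open [10].
- Acyclic monotone planar Boolean circuits can be evaluated in NC [11, 12].

### Results

Throughout, $n$ is the length of the input, circuits have bounded fan-in, and NC is logspace-uniform.

**Theorem 1.** The odometer and the final configuration of a finite sandpile on $\mathbb Z^2$, given as an array of unary grain counts, can be computed

1. in deterministic space $2^{O(\sqrt{\log n\log\log n})}$, and
2. for every fixed $\varepsilon>0$, by polylogspace-uniform circuits of depth $O(n^\varepsilon)$ and size $n^{O(\log n)}$.

The same holds, even with binary grain counts, on every finite connected undirected multigraph with a sink whose non-sink vertices induce a planar graph.

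**Corollary 2.** If two-dimensional sandpile prediction is P-hard under logspace or NC reductions, then every problem in P satisfies both bounds of Theorem 1. In particular,
$$\mathrm P\subseteq \mathrm{DSPACE}\big(2^{O(\sqrt{\log n\log\log n})}\big),$$
and hence $\mathrm P\neq\mathrm{PSPACE}$.

*Proof.* Such a reduction has polynomial output length and uses polylogarithmic space and depth. Both bounds are preserved when $n$ is replaced by a polynomial in $n$. The last assertion follows from the space hierarchy theorem. ∎

For comparison, the best known general simulation of time $t$ uses space $O(\sqrt{t\log t})$ [13]. It is essential that our bound is subpolynomial: by padding, there are P-complete problems solvable in space $n^\varepsilon$ for any fixed $\varepsilon>0$.

Theorem 1 follows from a general result. Vectors are compared coordinatewise, and adding a scalar adds it to every coordinate. A *monotone nonexpansive network* on a graph $G=(V,E)$, or *network* for short, is a map $F:\mathbb Z^V\to\mathbb Z^V$ such that $F_v(x)$ depends only on the coordinates in the closed neighbourhood $N[v]$, and
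$$x\le y+c\ \Longrightarrow\ F(x)\le F(y)+c\qquad\text{for every integer }c\ge0. \tag{1}$$

**Theorem 3.** Suppose the input describes a planar graph and a network $F$ on it with values in $\{0,\dots,K\}^V$, where $K=n^{O(1)}$ and $F$ can be evaluated in NC. Then the least fixed point of $F$ can be computed within both bounds of Theorem 1.

A *monotone Boolean network* is a family of monotone functions $f_v:2^V\to\{0,1\}$, where $f_v(X)$ depends only on $X\cap N[v]$. Write $f(X)=\{v:f_v(X)=1\}$. Its freezing dynamics is $X_{t+1}=X_t\cup f(X_t)$.

**Theorem 4.** Suppose the input describes a planar graph, an initial set $X_0$, and a monotone Boolean network that can be evaluated in $\mathrm{NC}^1$. Then the final state of the freezing dynamics can be computed in $\mathrm{NC}^3$. The state at any given time can be computed within both bounds of Theorem 1.

There is no restriction on degree or treewidth. So bootstrap percolation with arbitrary thresholds, and the computation of $k$-cores, are in NC on planar graphs. The freezing sandpile is a threshold network, so it is in NC too. This answers Open question 1 of [10] and settles all the cases left unclassified there.

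I do not prove that unrestricted sandpile prediction is in NC. The hypothesis in Corollary 2 is therefore stronger than $\mathrm P\ne\mathrm{NC}$. Some hypothesis is unavoidable, since if $\mathrm P=\mathrm L$ then every nontrivial problem in P is P-complete.

### The idea

Suppose we know the solution to within $K$ at every vertex, and we want to halve the uncertainty. Let $U$ be the unknown set where the solution lies in the upper half of its range.

Inside a small hole of $U$, solving with the largest possible boundary values gives an error of at most $K/2$, by (1). Once the small holes are filled, planarity lets us cut $U$ into small pieces along a few paths of a fixed spanning tree. These paths may be long, but each is specified by its two endpoints, so we can try all choices.

For the right choice, solving on the small pieces determines the solution to within $K/2$ everywhere, and we recurse. Wrong choices are harmless, because the result is checked exactly.

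Several ingredients are borrowed. The separators come from Lipton–Tarjan [14] and Thorup [15]. Section 3 adapts the standard perturbation that removes zero cycles from mean-payoff games. Recursive calls that need only be correct on small sets appear in Parys's algorithm for parity games [16]. Estimating an odometer by a linear problem appears in [17]. Section 7 uses Borůvka's halving argument.

## 2. Preliminaries

We may assume that $G$ is connected, by adding edges between its components. We have $|V|\le n$. A vertex set is *connected* if it induces a connected subgraph, and its *components* are those of that subgraph. We write $N(D)$ for the set of vertices outside $D$ with a neighbour in $D$.

Fix a spanning tree $T$ of $G$; one can be computed in $\mathrm{NC}^2$. A *$T$-path* is the vertex set of a path in $T$. Let $\mathcal P_\ell$ be the family of unions of at most $\ell$ $T$-paths. Listing endpoints gives $|\mathcal P_\ell|\le(n^2+1)^\ell$.

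In a rooted tree, a *root path* is a path starting at the root. Planarity is used only through the following fact.

**Separator lemma** ([15, Lemma 2.3], after [14]). Given a planar graph with a rooted spanning tree and nonnegative vertex weights, there are three root paths whose removal leaves only components of at most half the total weight.

We often use (1) in its local form: if $x\le y+c$ on $N[v]$ and $c\ge0$, then $F_v(x)\le F_v(y)+c$.

## 3. Making the fixed point unique

Call a network $H$ *strict* if it satisfies the following comparison principle:

> If $y_v\le H_v(y)$ and $x_v\ge H_v(x)$ at every vertex $v$ with $y_v>x_v$, then $y\le x$.

Let $F$ be as in Theorem 3, with least fixed point $u$. Put $M=n+1$ and define
$$H_v(z)=\max_{t\in\mathbb Z_{\ge0}}\Big(M\,F_v\big(\lfloor (z+t)/M\rfloor\big)-t\Big)-1 .$$
By (1), replacing $t\ge M$ by $t-M$ does not decrease the expression. So only $0\le t<M$ matters, and $H$ can be evaluated in NC. Its values lie in $[-1,MK-1]$.

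**Lemma 5.** $H$ is a strict network. It has a fixed point $z^*$, and $u=\lceil z^*/M\rceil$.

*Proof.* Locality is clear. If $x\le y+c$, comparing the term $t$ for $x$ with the term $t+c$ for $y$ gives $H(x)\le H(y)+c$. So $H$ is a network.

*Strictness.* Let $x,y$ satisfy the hypothesis of the comparison principle. Suppose that $\delta=\max_v(y_v-x_v)\ge1$, and let $v$ attain this maximum. Then
$$H_v(y)\le H_v(x)+\delta\le x_v+\delta=y_v\le H_v(y).$$
So for some $t\ge0$, with $b=\lfloor(y+t)/M\rfloor$, we have
$$y_v=MF_v(b)-t-1. \tag{2}$$
Put $b'=\lfloor(x+t+\delta-1)/M\rfloor$. The term $t+\delta-1$ in $H_v(x)$ gives $x_v\ge MF_v(b')-t-\delta$, that is, $y_v\ge MF_v(b')-t$. With (2), this yields $F_v(b')<F_v(b)$. Hence $b'_w<b_w$ for some vertex $w$.

Since $x_w+\delta\ge y_w$, this forces $x_w+\delta=y_w$ and $M\mid y_w+t$. Thus $w$ also attains $\delta$, and $y_w\equiv y_v+1\pmod M$ by (2). Repeating the argument shows that $y$ takes all $M$ residues. This is impossible, as $M>|V|$.

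*The fixed point.* The map $H$ is monotone and sends the finite box $[-1,MK-1]^V$ to itself, so it has a fixed point $z^*$. Since $H(Mu)=Mu-1$, strictness gives $z^*\le Mu$.

Choose $0\le t<M$ such that $M\nmid z^*_v+t+1$ for every $v$, and put $b=\lfloor(z^*+t)/M\rfloor$. We have $z^*_v+t+1\ge MF_v(b)$, and equality is excluded. Therefore $b\ge F(b)\ge0$. Iterating $F$ from $0$ shows that $u\le b$. So $z^*\ge Mb-t>Mu-M$. ∎

## 4. A cutting lemma

A *patch* is a nonempty connected set $\Omega\subseteq V$ such that $V\setminus\Omega$ has at most two components. One may think of a disc or an annulus. The set $V$ itself is a patch.

**Lemma 6.** Let $A\ge1$ and $B\ge2$ be integers, and call a patch *small* if it has fewer than $A$ vertices. Let $\Omega$ be a patch with $|\Omega|<BA$, and let $U\subseteq\Omega$. Then there is $P\in\mathcal P_{16B^4}$ such that:

- **(a)** every vertex of $P$ lies in $U$, or in a small patch $D\subseteq\Omega$ with $N(D)\subseteq U$;
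- **(b)** every component of $U\setminus P$ is contained in a small patch.

*Proof.* The *sides* of a component $C$ of $U$ are the components of $V\setminus C$. A side $D$ has $N(D)\subseteq C$. Its complement is connected, so $D$ is a patch. Call $D$ *light* if $D\subseteq\Omega$ and $|D|<A$, and *heavy* otherwise.

For distinct components $C,C'$ of $U$, let $E$ be the side of $C$ containing $C'$, and let $E'$ be the side of $C'$ containing $C$. The set $V\setminus E$ is connected, contains $C$ and avoids $C'$. So it lies in $E'$, that is,
$$E\cup E'=V. \tag{3}$$

**Step 1: a family of pairwise disjoint heavy sides has at most $B+1$ members.** At most $B-1$ members lie in $\Omega$, since each of these has at least $A$ vertices. Every other member contains a whole component of $V\setminus\Omega$, and there are at most two such components.

**Step 2: at most $B+1$ components of $U$ have three or more heavy sides.** Fix a vertex $r$. Let $I(C)$ be the union of $C$ and its sides not containing $r$. For each component with at least three heavy sides, choose two heavy sides not containing $r$.

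Process these components in order of nonincreasing $|I(C)|$, maintaining a family of disjoint heavy sides that is initially empty. When processing $C$, remove the member containing $C$, if there is one, and add the two chosen sides of $C$. The family grows each time, so by Step 1 it suffices to check that it stays disjoint.

Let $D'$ be a retained member. It is a side of an earlier component $C'$; define $E,E'$ as above. Since $D'\ne E'$, (3) gives $D'\subseteq E$. If $r\notin E$, then $r\in E'$ and
$$I(C')=V\setminus E'\subseteq E\subsetneq I(C),$$
contrary to the order. So $r\in E$. Hence $E$ is not a chosen side of $C$, and $D'$ is disjoint from both chosen sides.

**Step 3: only $2B$ components need cutting.** A component of $U$ that lies in a light side of another component is already contained in a small patch. Call the other components *principal*.

For principal $C$, let $\widehat C$ be the union of $C$ and its light sides. This is a connected subset of $\Omega$, and the components of its complement are the heavy sides of $C$.

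The sets $\widehat C$ are pairwise disjoint. Indeed, if $C\ne C'$ are principal, then $E$ and $E'$ are heavy. So $\widehat C\subseteq V\setminus E\subseteq E'$, and $E'$ is disjoint from $\widehat{C'}$.

Call a principal component $C$ *bad* if $\widehat C$ is not a small patch. Then $|\widehat C|\ge A$, or $C$ has at least three heavy sides. So there are at most $(B-1)+(B+1)=2B$ bad components.

**Step 4: cutting a bad component $C$.** Contract each heavy side of $C$ to one vertex, called a terminal. This gives a planar graph $G'$ whose vertices are those of $\widehat C$ and at most $B+1$ terminals. The edges of $T$ still connect $G'$. Choose a spanning tree $T'$ of $G'$ among them, and root it anywhere.

Let $S$ initially consist of the root and the root paths to all terminals. Perform $\lceil\log_2B\rceil\le B$ rounds of the following operation. For each component $W$ of $G'-S$ with $|W|\ge A$, apply the separator lemma to $(G',T')$ with weight 1 on $W$ and 0 elsewhere, and add the three paths to $S$.

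Each round treats fewer than $B$ components, and splits each of them into parts of at most half its size. At the end, every component of $G'-S$ has fewer than $A$ vertices, and $S$ is a union of at most $B+2+3B^2\le4B^2$ root paths.

Deleting the terminals splits each root path into at most $B+2\le2B$ $T$-paths. Hence $P_C=S\cap\widehat C$ belongs to $\mathcal P_{8B^3}$.

Since $S$ is connected, each component of $G'-S$ has connected complement in $G'$. This remains true in $G$, because the contracted sets are connected. So every component of $\widehat C\setminus P_C$ is a small patch.

Finally, let $P$ be the union of the sets $P_C$ over all bad $C$. Then $P\in\mathcal P_{16B^4}$. Property (a) holds because $P_C\subseteq\widehat C$, and (b) follows from Steps 3 and 4. ∎

## 5. The algorithm

Let $H$ be a strict network. A *window* is a pair of integer vectors $\psi\le\varphi$. A vector $z$ with $\psi\le z\le\varphi$ is

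- a *subsolution* if $z_v\le H_v(z)$ whenever $z_v>\psi_v$, and its *support* is $\{v:z_v>\psi_v\}$;
- a *supersolution* if $z_v\ge H_v(z)$ whenever $z_v<\varphi_v$, and its *support* is $\{v:z_v<\varphi_v\}$.

The vector $\psi$ is a subsolution, and the maximum of two subsolutions is a subsolution. By strictness, **every subsolution lies below every supersolution of the same window**.

The dual $\overline H(z)=-H(-z)$ is also a strict network. Negation turns its subsolutions in the window $(-\varphi,-\psi)$ into the supersolutions of $H$ in $(\psi,\varphi)$, with the same supports.

Fix an integer $B\ge2$. The following procedure takes integers $a,k\ge0$ and a window with $\varphi-\psi\le2^k-1$.

> **Procedure** $\mathrm{Raise}_H(a,k,\psi,\varphi)$
>
> If $a=0$ or $k=0$, return $\psi$. Otherwise put $\kappa=2^{k-1}-1$.
>
> 1. Compute $x=-\mathrm{Raise}_{\overline H}(a-1,k,-\varphi,-\psi)$.
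> 2. For every $P\in\mathcal P_{16B^4}$, let $\psi^P$ equal $\max(\psi,x-\kappa)$ on $P$ and $\psi$ elsewhere. Compute $Y^P=\mathrm{Raise}_H(a-1,k,\psi^P,\varphi)$.
> 3. For every such $P$, compute $Z^P=\mathrm{Raise}_H\big(a,k-1,Y^P,\min(\varphi,Y^P+\kappa)\big)$.
> 4. Return the maximum of $\psi$ and all those $Z^P$ that are subsolutions in $(\psi,\varphi)$.

**Proposition 7.** The procedure returns a subsolution in $(\psi,\varphi)$. It dominates every subsolution whose support is contained in a patch with fewer than $B^a$ vertices.

*Proof.* We use induction on $a+k$, for all strict networks at once. If $a=0$ there is no such patch. If $k=0$ then $\psi=\varphi$. So let $a,k\ge1$.

By induction, each recursive call returns a vector in its window. Hence all the windows used are valid. By step 4, the output is a subsolution.

Fix a patch $\Omega$ with $|\Omega|<B^a$, and let $y$ be the greatest subsolution with support in $\Omega$. It suffices to find one $P$ such that $Z^P\ge y$ and $Z^P$ passes the test in step 4.

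By maximality,
$$y_v\ge H_v(y)\qquad\text{for all }v\in\Omega\text{ with }y_v<\varphi_v, \tag{4}$$
since otherwise we could increase $y_v$ by one. Put
$$U=\{v:y_v>\psi_v+\kappa\}\subseteq\Omega .$$
Since $\varphi-\psi\le2\kappa+1$,
$$\varphi\le y+\kappa\quad\text{on }U. \tag{5}$$
Let $P$ be given by Lemma 6 with $A=B^{a-1}$. Write $Y=Y^P$ and $Z=Z^P$.

**Claim 1: $y\le x$ everywhere, and $x\le y+\kappa$ on $P$.**

By induction for $\overline H$, the vector $x$ is a supersolution, and it lies below every supersolution supported in a small patch. Being a supersolution, it satisfies $y\le x$. On $U$ we have $x\le\varphi\le y+\kappa$.

By Lemma 6(a), it remains to treat a small patch $D\subseteq\Omega$ with $N(D)\subseteq U$. Define $w=\min(\varphi,y+\kappa)$ on $D$ and $w=\varphi$ elsewhere. By (5), $w\le y+\kappa$ on $D\cup N(D)$. If $w_v<\varphi_v$, then $v\in D$, $w_v=y_v+\kappa$ and $y_v<\varphi_v$. So (1) and (4) give
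$$H_v(w)\le H_v(y)+\kappa\le y_v+\kappa=w_v .$$
Thus $w$ is a supersolution supported in $D$. Hence $x\le w$, and so $x\le y+\kappa$ on $D$. This proves Claim 1.

Claim 1 and the definition of $U$ give
$$\psi^P\le y\ \text{ everywhere},\qquad y-\kappa\le\psi^P\ \text{ outside }U\setminus P. \tag{6}$$

**Claim 2: $Y\ge y-\kappa$.**

Outside $U\setminus P$, this follows from (6) and $Y\ge\psi^P$.

Let $C$ be a component of $U\setminus P$. Define $y'=\max(\psi^P,y-\kappa)$ on $C$ and $y'=\psi^P$ elsewhere. Since $N(C)$ avoids $U\setminus P$, (6) gives $y\le y'+\kappa$ on $C\cup N(C)$. If $y'_v>\psi^P_v$, then $v\in C\subseteq U$ and
$$y'_v=y_v-\kappa\le H_v(y)-\kappa\le H_v(y').$$
So $y'$ is a subsolution in $(\psi^P,\varphi)$. By Lemma 6(b), its support lies in a small patch. By induction $Y\ge y'$, which proves Claim 2.

**Claim 3: $Z\ge y$.**

By Claim 2, the vector $y''=\max(Y,y)$ lies in the window of step 3. If $y''_v>Y_v$, then $y''_v=y_v>\psi_v$. In that case $v\in\Omega$ and $y''_v\le H_v(y)\le H_v(y'')$. So $y''$ is a subsolution in that window, with support in $\Omega$. By induction $Z\ge y''\ge y$.

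**Claim 4: $Z$ is a subsolution in $(\psi,\varphi)$.**

We have $\psi\le\psi^P\le Y\le Z\le\varphi$. Suppose $Z_v>\psi_v$. There are three cases.

- If $Z_v>Y_v$, then $Z_v\le H_v(Z)$, because $Z$ is a subsolution in the window of step 3.
- If $Z_v=Y_v>\psi^P_v$, then $Z_v\le H_v(Y)\le H_v(Z)$, because $Y$ is a subsolution in the window of step 2.
- If $Z_v=\psi^P_v>\psi_v$, then $y_v\ge Z_v>\psi_v$ by (6). By Claim 3, $Z_v\le y_v\le H_v(y)\le H_v(Z)$.

Claims 3 and 4 complete the induction. ∎

### Proof of Theorem 3

Take $H$ from Section 3. Run the procedure with
$$\psi=-1,\qquad\varphi=MK-1,\qquad a=\lceil\log_B(n+1)\rceil,\qquad k=\lceil\log_2(MK+1)\rceil=O(\log n).$$
The fixed point $z^*$ is both a subsolution and a supersolution, and $V$ is a patch with fewer than $B^a$ vertices. By Proposition 7 the output is at least $z^*$, and by comparison it is at most $z^*$. Lemma 5 then gives $u$.

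*Depth and size.* All vectors have polynomially bounded entries. The number of choices of $P$ is at most $L=(n^2+1)^{16B^4}$, and we treat them in parallel. Apart from its recursive calls, one call needs size $L\,n^{O(1)}$ and depth $d=B^4\log^{O(1)}n$. The depth therefore satisfies
$$D(a,k)\le2D(a-1,k)+D(a,k-1)+d,\qquad D(0,k)=D(a,0)=0 .$$
By induction and Pascal's rule,
$$D(a,k)+\tfrac d2\le\tfrac d2\,2^a\binom{a+k}{a}. \tag{7}$$
The recursion tree has height at most $a+k$ and branching at most $2L+1$. So the circuit has size $n^{O(B^4\log n)}$. A gate is named by its position in this tree, so the circuit is polylogspace-uniform when $B$ is fixed.

*Space.* Run through the choices of $P$ one at a time, storing only the endpoints of the current paths. Never store a vector; instead, recompute each entry when it is requested. A call then needs $O(d)$ bits of its own, and at most one instance of each of its three kinds of subcall is alive at any moment. So the space satisfies the same recurrence, and obeys (7) up to a constant factor.

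*Choice of $B$.* Let $B=2^\beta$ with $2\le\beta\le\log_2 n$. Then $a=\Theta((\log n)/\beta)$ and $(a+k)/a=O(\beta)$. Using $\binom{a+k}a\le(e(a+k)/a)^a$, the depth and the space are at most
$$\log^{O(1)}n\cdot 2^{O\left(\beta+\frac{\log\beta}{\beta}\log n\right)} .$$
Taking $\beta=\lceil\sqrt{\log n\log\log n}\,\rceil$ gives the first bound. Taking $\beta$ to be a large constant depending on $\varepsilon$ gives the second. ∎

## 6. Sandpiles: proof of Theorem 1

**Finite graphs.** Consider a connected multigraph with a sink, given by its list of edges. Let $V$ be the set of non-sink vertices, $m_{vw}$ the number of edges between $v$ and $w$, and $s\ge0$ the initial configuration. A vertex $v\in V$ with at least $\deg v$ grains may topple, sending one grain along each edge. Let $u$ be the odometer and $s^\circ$ the final configuration. Define
$$\Phi_v(z)=\Big\lfloor\frac{s_v+\sum_{w\in V}m_{vw}z_w}{\deg v}\Big\rfloor .$$
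Since $\sum_{w\in V} m_{vw}\le\deg v$, the map $\Phi$ is a network on the planar graph induced by $V$.

From $0\le s^\circ_v<\deg v$ we get $\Phi(u)=u$. Moreover, $u\le z$ for every integer vector $z\ge0$ with $\Phi(z)\le z$. This is the least action principle [18]. To see it, note that $v$ can topple for the $j$-th time only if the current toppling counts $c$ satisfy $\Phi_v(c)\ge j$. So the inequality $c\le z$ is preserved at every step.

It remains to reduce to polynomial range. Let $\Delta$ be the Laplacian with the row and column of the sink removed, so that $s^\circ=s-\Delta u$. The entries of $\Delta^{-1}$ lie in $[0,|V|]$: each is nonnegative and at most an effective resistance to the sink. Put
$$g=\Delta^{-1}s,\qquad K=|V|\sum_{v\in V}\deg v,\qquad p=\max(0,\lceil g\rceil-K).$$
These can be computed in NC [19], and $K=n^{O(1)}$. Since $u=g-\Delta^{-1}s^\circ$, we have $g-K\le u\le g$. Hence $p\le u\le p+K$.

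Let $F(e)$ be $\Phi(p+e)-p$, with each coordinate truncated to $[0,K]$. This is a network that can be evaluated in NC, and $u-p$ is a fixed point of it. Its least fixed point $e$ therefore satisfies $e\le u-p$. It follows that $\Phi(p+e)-p\le u-p\le K$, so the upper truncation is inactive at $e$. Thus $\Phi(p+e)\le p+e$, and least action gives $u\le p+e$.

So $u=p+e$. Theorem 3 computes $e$, and hence $u$ and $s^\circ=s-\Delta u$.

**The lattice $\mathbb Z^2$.** Suppose the input array holds $m\le n$ grains. Enlarge it by $2m+1$ cells in every direction, make the outside a sink, and stabilize.

Every toppled cell is joined to the original array by a path of toppled cells. If two adjacent cells both topple, then the one whose last toppling is earlier ends with at least one grain.

If a boundary cell toppled, there would be a path of at least $2m+2$ toppled cells. It contains $m+1$ disjoint adjacent pairs, and so ends with more than $m$ grains. This is impossible. Hence no boundary cell topples, and the finite stabilization is the stabilization on $\mathbb Z^2$. ∎

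## 7. Freezing networks: proof of Theorem 4

### The state at a given time

The dynamics stops within $|V|$ steps, so we may assume $t\le|V|$. Put $F_v(z)=t+1$ for $v\in X_0$. For other $v$, let $F_v(z)$ be the largest $j\in\{1,\dots,t\}$ with $f_v(\{w:z_w>j\})=1$, or $0$ if there is none.

If $z\le z'+c$, then $\{z>j\}\subseteq\{z'>j-c\}$. So $F$ is a network. Any fixed point $z$ satisfies
$$\{z>t\}=X_0,\qquad \{z>j-1\}=X_0\cup f(\{z>j\})\quad(1\le j\le t).$$
By monotonicity, $X_{i+1}=X_0\cup f(X_i)$. Hence $\{z>0\}=X_t$, and Theorem 3 applies.

### The final state when it is connected

The final state is the least fixed point of $X\mapsto X_0\cup f(X)$. So it suffices to compute the least fixed point $X^*$ of an arbitrary monotone Boolean network $f$ on $G$.

**Lemma 8.** There is an $\mathrm{NC}^2$ algorithm that outputs $X^*$ whenever $X^*$ is nonempty and connected.

*Proof.* Call a set $Z$ *$P$-blocking* if $P\subseteq Z$ and $f_v(V\setminus Z)=0$ for all $v\in Z\setminus P$. The set $P$ is $P$-blocking, and so is any union of $P$-blocking sets.

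For each $P\in\mathcal P_{12}$, put $Z_0(P)=P$. Let $Z_{t+1}(P)$ be the union of $P$ and all $P$-blocking sets of the form
$$P\cup Z_t(P_1)\cup\dots\cup Z_t(P_{13}),\qquad P_1,\dots,P_{13}\in\mathcal P_{12}.$$
Thus every $Z_t(P)$ is $P$-blocking. The algorithm outputs $V\setminus Z_\tau(\emptyset)$, where $\tau=\lceil\log_2(n+1)\rceil$. Each round has polynomial size and depth $O(\log n)$.

Put $Z^*=V\setminus X^*$. If $Z$ is $\emptyset$-blocking, then $f(V\setminus Z)\subseteq V\setminus Z$, so $Z\subseteq Z^*$. It remains to show that $Z^*\subseteq Z_\tau(\emptyset)$.

Contract $X^*$ to a vertex $\rho$. Choose a spanning tree $T'$ of the resulting planar graph among the edges of $T$, and root it at $\rho$. A *branch* is a root path with $\rho$ deleted, and its *tip* is its end farthest from $\rho$. Nonempty branches are $T$-paths inside $Z^*$. The part of a branch outside any union of branches is empty, or is a subpath containing the tip.

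**Claim.** If $P$ is a union of at most 12 branches, and $W$ is a component of $Z^*\setminus P$ with $|W|<2^t$, then $W\subseteq Z_t(P)$.

The case $P=\emptyset$, $t=\tau$ proves the lemma. The claim is vacuous for $t=0$. Assume it for $t$, and let $|W|<2^{t+1}$.

Every branch with tip in $W$ lies in $W\cup P$. So $T'$ restricts to a spanning tree of the graph induced on $W\cup P\cup\{\rho\}$. Apply the separator lemma twice in this graph. We obtain a union $Q\subseteq W\cup P$ of at most six branches such that each component $C$ of $(W\cup P)\setminus Q$ contains at most half of $W$, and the tips of at most six of the given branches of $P$.

Let $P_C$ be the union of $Q$ and the given branches with tip in $C$. It is a union of at most 12 branches, and
$$P\cap C\subseteq P_C\subseteq P\cup Q .$$
Each component $W'$ of $W\setminus Q$ lies in some $C$, so $|W'|<2^t$. It avoids $P_C$, and $N(W')\cap Z^*\subseteq Q\cup(P\cap C)\subseteq P_C$. So $W'$ is a component of $Z^*\setminus P_C$, and $W'\subseteq Z_t(P_C)$ by induction. Therefore
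$$Z=P\cup Z_t(Q)\cup\bigcup_C Z_t(P_C)$$
contains $W\cup P$. At most 12 of the sets $P_C$ differ from $Q$, so $Z$ is one of the sets tested by the algorithm.

We check that $Z$ is $P$-blocking. Let $v\in Z\setminus P$.

- If $v\notin Q$, then $v\in Z_t(P')\setminus P'$, where $P'$ is $Q$ or some $P_C$. Monotonicity gives $f_v(V\setminus Z)=0$.
- If $v\in Q$, then $v\in W$, so $N[v]\cap Z^*\subseteq W\cup P\subseteq Z$. Hence $f_v(V\setminus Z)\le f_v(X^*)=0$.

Thus $W\subseteq Z\subseteq Z_{t+1}(P)$. ∎

### The final state in general

We maintain a set $X\subseteq X^*$, initially empty. Write $X^+=X\cup f(X)\subseteq X^*$. Call a component of $X^+$ *active* if it is not contained in $X$. If no component is active, then $f(X)\subseteq X$, and so $X=X^*$.

For $s\in X^+$, let $R_s$ be the least fixed point of the monotone Boolean network
$$f^s_v(R)=1\iff v=s,\ \text{ or }\ v\text{ has a neighbour in }R\text{ and }v\in X\cup f(X\cup R).$$
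The set $R_s$ contains $s$, is connected, and lies in $X^*$. One round computes all the sets $R_s$ in parallel by Lemma 8, and replaces $X$ by
$$X'=\bigcup_{s\in X^+}R_s\ \supseteq\ X^+ .$$

If $s$ lies in the component $C$ of $X^+$, then $C\subseteq R_s$. By minimality, $R_s$ is therefore the same set for all $s\in C$; call it $R_C$. If $C$ is not active, then $R_C=C\subseteq X$.

We show that each round at least halves the number of active components. Let $C'$ be an active component of $(X')^+$, and take $v\in C'\setminus X'$. Then $f_v(X')=1$, while $f_v(X)=0$ because $v\notin X^+$. So $v$ has a neighbour in $X'\setminus X$. This neighbour lies in $R_{C_1}$ for some active component $C_1$ of $X^+$.

Since $v\notin R_{C_1}$, we have $f_v(X\cup R_{C_1})=0$. So $v$ also has a neighbour in $X'\setminus(X\cup R_{C_1})$. That neighbour lies in $R_{C_2}$ for some active $C_2\ne C_1$.

Both $R_{C_1}$ and $R_{C_2}$ are connected, so $C'$ contains $C_1$ and $C_2$. Thus every new active component contains two old ones.

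After $\lceil\log_2(n+1)\rceil$ rounds, no component is active and $X=X^*$. Each round has depth $O(\log^2n)$, so the algorithm is in $\mathrm{NC}^3$. ∎

## 8. Open questions

Is two-dimensional sandpile prediction in NC, or at least in polylogarithmic space? Our proof also does not cover the Moore neighbourhood, whose graph is not planar, or the state of a non-freezing sandpile at a prescribed parallel time, which is studied in [20].
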